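\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title[Blow-up under detailed balance]{Blow-up under detailed balance for reaction-diffusion systems with volume or boundary reactions}
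\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Reaction-diffusion systems, nonlinear boundary conditions, mass action kinetics, detailed balance, self-similar blow-up, global attractors.}
\subjclass[2020]{35K57, 35K60, 35B44, 35B41, 92E20}

\begin{abstract}
We determine the orders of reaction for which conservation of mass and detailed balance force all solutions of a mass action reaction-diffusion system to remain smooth. For reactions in the volume we construct reversible networks, of order three in dimensions $n\geq 2$ and of order four for $n=1$, with solutions that blow up in finite time in every smooth bounded domain. The known global existence theorems are thus optimal in the order. For reactions on the boundary, which lead to nonlinear Robin conditions, blow-up occurs for bimolecular networks if $n\geq 3$ and for order three if $n=2$. In the remaining boundary cases we prove uniform bounds, which give global attractors for bimolecular boundary reactions in the plane.
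\end{abstract}

\maketitle

\section{Introduction}

This article asks whether the laws of thermodynamics keep the solutions of a reaction-diffusion system smooth. For a vector of concentrations $u(t,x)\in[0,\infty)^N$ we study
\begin{alignat}{3}
\partial_t u_i-d_i\Delta u_i&=f_i(u)&\qquad&\text{in }\Omega,&\qquad&t>0,\nonumber\\
d_i\partial_\nu u_i&=g_i(u)&&\text{on }\Gamma,&&t>0,\label{sys}\\
u|_{t=0}&=u_0&&\text{in }\Omega.&&\nonumber
\end{alignat}
The domain $\Omega\subset\R^n$, $n\geq1$, is bounded and smooth, $\nu$ is the outer normal of $\Gamma=\partial\Omega$, and the $d_i$ are positive constants. The nonlinearities come from a \textsl{network}, that is, from finitely many reversible reactions $y\rightleftharpoons y'$ with $y,y'\in\N_0^N$ and rate constants $\kappa^\pm>0$. The law of mass action associates to it the polynomial
$$R(u)=\sum_{y\rightleftharpoons y'}\big(\kappa^+u^y-\kappa^-u^{y'}\big)(y'-y).$$
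The reactions take place either in the volume or on the surface:
$$\text{(V)}\quad f=R,\ \ g=0;\qquad\qquad\text{(S)}\quad f=0,\ \ g=R.$$
The \textsl{order} of the network is the largest of the numbers $|y|=\sum_iy_i$ and $|y'|$. We call the network \textsl{closed} if there are $w,u^\infty\in(0,\infty)^N$ such that every reaction satisfies
\begin{equation}\label{closed}
w\cdot y=w\cdot y',\qquad \kappa^+(u^\infty)^y=\kappa^-(u^\infty)^{y'}.
\end{equation}
These conditions are conservation of mass and detailed balance. They imply that $\int_\Omega w\cdot u$ is constant along solutions and that the free energy $\sum_i\int_\Omega u_i(\log(u_i/u_i^\infty)-1)$ does not increase.

Meyries \cite{Mey12} showed that systems like (\ref{sys}) generate a compact local semiflow in a nonlinear phase space of high regularity, and that a priori bounds in a H\"older norm yield a global attractor there. This leaves the problem of deriving such bounds from the physical structure. In case (V) the problem has a long history, see the survey \cite{Pie10}. Every closed network has global renormalized solutions \cite{Fis15}, which agree with the classical solution as long as it exists \cite{Fis17}. Classical solutions are global for order two in every dimension \cite{CGV19,Sou18,FMT20} (see also \cite{BDD26}), and for order three if $n=1$ \cite{Tan18,STY23}. On the other hand, Pierre and Schmitt \cite{PS97,PS23} proved that dissipation of mass alone does not exclude blow-up. Their nonlinearities are fitted to an explicit singular solution and are not those of a closed network. To our knowledge it has remained open whether a closed network, of any order and in any dimension, can blow up. For boundary reactions, the global existence theorems in \cite{SM16,MT23} rest on additional one-sided bounds for partial sums of the nonlinearities.

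We answer the question for all orders and dimensions. Initial values are understood to be smooth, nonnegative and compatible with the boundary condition.

\begin{thm}\label{main}
Let $k,n\geq1$ and let $\Omega\subset\R^n$ be any smooth bounded domain. Consider the assertion that (\ref{sys}) has a global classical solution for all closed networks of order at most $k$, all $d_i>0$ and all initial values.
\begin{enumerate}
\item[(a)] In case \emph{(V)} it holds if and only if $k\leq2$ or $(n,k)=(1,3)$.
\item[(b)] In case \emph{(S)} it holds if and only if $(n-1)(k-1)\leq1$.
\end{enumerate}
\end{thm}

Sufficiency in (a) is the content of the results quoted above. The other three implications are proved here. In particular, bimolecular reactions never cause blow-up in the volume, but they can do so on the wall of a three-dimensional container. The counterexamples are described by the next theorem, in which
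$$\alpha=\frac{2}{k-1}\quad\text{in case (V)},\qquad \alpha=\frac1{k-1}\quad\text{in case (S)}.$$

\begin{thm}\label{blow}
Assume one of the following situations.
\begin{enumerate}
\item[(i)] Case \emph{(V)}, with $n\geq2$, $k=3$ or $n=1$, $k=4$, and two diffusivities $d_1<d_2$ with sufficiently large ratio.
\item[(ii)] Case \emph{(V)}, with $n\geq1$, any two diffusivities $d_1<d_2$, and sufficiently large $k$.
\item[(iii)] Case \emph{(S)}, with $n\geq3$, $k=2$ or $n=2$, $k=3$, and the three diffusivities $d,1,1/d$, where $d>0$ is sufficiently small.
\end{enumerate}
Then there is a closed network, with $|y|=|y'|=k$ in every reaction and with one of the given diffusivities assigned to each species, which has the following property.

Let $\Omega\subset\R^n$ be a smooth bounded domain, and let $x_0\in\Omega$ in case \emph{(V)} and $x_0\in\Gamma$ in case \emph{(S)}. Let $\bar u\in C^\infty(\ol\Omega,\R^N)$ be positive, $1\leq q<n/\alpha$ and $\eps>0$. Then there is a positive initial value with $|u_0-\bar u|_{L_q(\Omega)}<\eps$ whose solution has maximal existence time $T<\eps$ and satisfies
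$$c\,(T-t)^{-\alpha/2}\leq u_i(t,x_0)\leq|u(t)|_{L_\infty(\Omega)}\leq C(T-t)^{-\alpha/2}$$
for some $c,C>0$, all $t\in[0,T)$ and all $i$.
\end{thm}

The blow-up data are thus dense in the nonnegative cone of $L_q$, and they come arbitrarily close to the equilibrium $u^\infty$. For $n=k=3$ any ratio $d_2/d_1>27/2$ is admissible in (i). If all diffusivities are equal, then $w\cdot u$ solves the heat equation and all solutions are bounded. By (ii), any deviation from equality allows blow-up at high order. Our networks have many species, and their rate constants come from a fixed point argument. We make no claim about a prescribed small network, such as a single reversible reaction.

Let us sketch the construction. We first look for positive self-similar densities which concentrate at a point although their source terms have a strictly negative sum. Mass is then moved inwards merely by switching between different diffusivities, and there is some mass to spare. In the volume this is the mechanism of \cite{PS97}. On the boundary we find such densities by a separation argument.

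The spare mass is used as fuel. At a small rate a molecule is turned into a short-lived intermediate. This intermediate descends a long ladder of energy levels, and on the way it samples the local composition of the mixture and switches other molecules as required. Every step lowers the energy, so that the reverse reactions demanded by (\ref{closed}) can be made as slow as we like. The self-similar solution survives these approximations after finitely many parameters are adjusted.

Several ideas used here have a history. The simulation of given kinetics by fast intermediates is classical, see \cite{Wil00}. The evaluation of a function by sampling is as in \cite{KO94}, and irreversible limits of detailed balance are studied in \cite{GY11}. The strategy of programming a blow-up into an equation while keeping its physical identities is that of Tao \cite{Tao16}. The passage from a self-similar solution to a bounded domain is a stability argument of finite codimension, in the spirit of \cite{BK94,CRS19}.

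The paper proceeds as follows. Section 2 provides the self-similar function spaces and the concentrating densities. The network is built in Section 3, and Theorem \ref{blow} is proved in Section 4. In Section 5 we derive a priori bounds and attractors for boundary reactions and complete the proof of Theorem \ref{main}.

\textbf{Notation.} Positive means strictly positive, in every component. For $u\geq0$ we put $|u|=\sum_iu_i$, and $\jx=(1+|x|^2)^{1/2}$ for $x\in\R^n$. The relation $a\lesssim b$ stands for $a\leq Cb$ with an inessential constant $C$. We use the local regularity theory of linear parabolic problems \cite{LSU68} without further comment. Since $R_i(u)\geq0$ whenever $u\geq0$ and $u_i=0$, positive data lead to positive solutions.

\section{Self-similar function spaces and concentrating densities}

In Sections 2--4 we assume one of the situations of Theorem \ref{blow}, so that $k\geq2$ and $0<\alpha\leq1$. In case (V) we set $m=n$ and $\Omega_0=\R^n$. In case (S) we set $m=n-1$ and $\Omega_0=\R^m\times(0,\infty)$. With $\tau=-t$ let
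$$\Sigma=\big(\R^m\times[0,\infty)\big)\setminus\{(0,0)\},\qquad r=(|x|^2+\tau)^{1/2},\qquad\vartheta=\tau/r^2\quad\text{for }(x,\tau)\in\Sigma.$$
For $j\geq0$ we work with the Banach spaces
$$H_j=\big\{r^{-j\alpha}\varphi(\vartheta)\;:\;\varphi\in C[0,1]\big\},$$
normed by $\max|\varphi|$. They consist of the continuous functions on $\Sigma$ which are radial in $x$ and homogeneous of degree $-j\alpha$ under $(x,\tau)\mapsto(sx,s^2\tau)$. The dense subspace $H_j^\infty$ is defined by $\varphi\in C^\infty[0,1]$, or equivalently by smoothness on $\Sigma$.

For $d>0$ put $T_s\phi(x,\tau)=\big(e^{ds\Delta}\phi(\cdot,\tau+s)\big)(x)$, with the heat semigroup of $\R^m$. In case (V) we define
$$\cG_d\phi=\int_0^\infty T_s\phi\D s,\qquad D_du=(\partial_t-d\Delta)u.$$
In case (S) we define
$$\cG_d\phi=\int_0^\infty T_s\phi\,\frac{\D s}{\sqrt{\pi ds}},\qquad D_du=\sqrt d\,\cD_{1,d}u=d\,\cD_{1/d,1}u,$$
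where $\cD_{a,b}=(a\partial_t-b\Delta)^{1/2}$ is given for $a,b\geq0$ by
\begin{equation}\label{half}
\cD_{a,b}u(x,\tau)=\frac1{2\sqrt\pi}\int_0^\infty\Big(u(x,\tau)-\big(e^{bs\Delta}u(\cdot,\tau+as)\big)(x)\Big)\frac{\D s}{s^{3/2}}.
\end{equation}

\begin{lem}\label{green}
The following holds in both cases.
\begin{enumerate}
\item[(a)] The operator $\cG_d:H_k\to H_1$ is compact and maps positive functions to positive functions.
\item[(b)] If $\phi\in H_k$, $\cG_d\phi\leq0$ and $\cG_d\phi(z)=0$ for some $z\in\Sigma$, then $\phi(z)\geq0$.
\item[(c)] For $u\in H_1^\infty$ we have $D_du\in H_k^\infty$ and $\cG_dD_du=u$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(I)} On $\{r=1\}$ we have $|T_s\phi|\lesssim\min\{1,s^{-k\alpha/2}\}|\phi|_{H_k}$. Indeed, $|\phi(\cdot,\tau+s)|\leq s^{-k\alpha/2}|\phi|_{H_k}$, and the region $\{r\leq1/2\}$, outside of which $\phi$ is bounded, has Gaussian weight $O(e^{-c/s})$. For the same reason $T_s\phi\to\phi$ pointwise as $s\to0$. Since $k\alpha=\alpha+2$ in case (V) and $k\alpha=\alpha+1$ in case (S), the integral defining $\cG_d\phi$ converges uniformly on $\{r=1\}$ and has degree $-\alpha$. The identity
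$$T_s\phi(x,\tau)=(\tau+s)^{-k\alpha/2}\Big(e^{\frac{ds}{\tau+s}\Delta}\phi(\cdot,1)\Big)\big(x/\sqrt{\tau+s}\big)$$
shows that the $T_s\phi$ are equicontinuous on $\{r=1\}$ for $|\phi|_{H_k}\leq1$ and $s$ in a compact subset of $(0,\infty)$. This gives (a).

\textbf{(II)} In case (V), assertion (b) follows from $\cG_d\phi-T_s\cG_d\phi=\int_0^sT_\sigma\phi\D\sigma$ on dividing by $s$ and letting $s\to0$. Assertion (c) follows from $\partial_sT_su=-T_sD_du$.

\textbf{(III)} In case (S) the function $\cG_d\phi$ is the trace of the single layer potential
\begin{equation}\label{layer}
\hat u(x,x_n,\tau)=\int_0^\infty e^{-x_n^2/(4ds)}\,T_s\phi(x,\tau)\frac{\D s}{\sqrt{\pi ds}}.
\end{equation}
It solves $\partial_t\hat u=d\Delta\hat u$ in $\Omega_0$, with $d\partial_\nu\hat u=\phi$ at every point of $\Sigma$. It is continuous away from the space-time origin and has degree $-\alpha$, so that it tends to zero uniformly as $t\to-\infty$. If $\cG_d\phi\leq0$, then $\hat u\leq0$ by the maximum principle, and (b) follows.

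For $u\in H_1^\infty$ consider the solution of the Dirichlet problem,
$$\int_0^\infty\frac{x_n}{\sqrt{4\pi d}\,s^{3/2}}\,e^{-x_n^2/(4ds)}\,T_su\D s.$$
It has degree $-\alpha$ and is smooth up to the boundary, away from the origin. Applying $d\partial_\nu$ to it gives $\sqrt d\,\cD_{1,d}u$. By uniqueness for the Neumann problem it equals (\ref{layer}) with $\phi=D_du$, which proves (c).
\end{proof}

For boundary reactions we need a Liouville property. By a jump generator we mean an operator on $\R$ of the form
$$Ah(\xi)=c\,h'(\xi)+\int_\R\big(h(\xi+z)-h(\xi)-z\,1_{\{|z|<1\}}h'(\xi)\big)\,\ell(\mathrm dz)$$
with a measure $\ell\geq0$ that integrates $\min\{1,z^2\}$. It is applied only to smooth functions for which the integral converges.

\begin{lem}\label{liou}
Let $A_1,A_2$ be jump generators, where $\ell_1$ has unbounded support and $\ell_2$ has support $\R$. Suppose there is a function $V$ with $V(\xi)\to\infty$ as $|\xi|\to\infty$ and $\min\{A_1V,A_2V\}\leq0$ outside a compact set. Then every $h\geq0$ with $A_1h\leq0$ and $A_2h\leq0$ is constant.
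\end{lem}

\begin{proof}
At a global minimum of $h+\eps V$ we have $A_i(h+\eps V)>0$, and hence $A_iV>0$, for $i=1,2$. These minima therefore lie in a fixed compact set. Letting $\eps\to0$ we see that $h$ attains its infimum at some $\xi$. Now $A_2h(\xi)\leq0$ forces $h$ to be constant.
\end{proof}

We can now produce the densities from which the singular solution will be built.

\begin{prop}\label{dens}
There are positive functions $u_a\in H_1^\infty$, one for each of the diffusivities $d_a$ in Theorem \ref{blow}, such that
\begin{equation}\label{neg}
\sum_aD_{d_a}u_a<0\qquad\text{on }\Sigma.
\end{equation}
\end{prop}

\begin{proof}
\textbf{(I)} In case (V) it suffices to find a smooth function $\Psi$ on $\Sigma$, radial in $x$ and of degree $2-\alpha$, with
\begin{equation}\label{psi}
d_1\Delta\Psi<\partial_t\Psi<d_2\Delta\Psi.
\end{equation}
Indeed, for small $\eta>0$ the smooth functions $u_1=-D_{d_2}\Psi-\eta\,\cG_{d_1}r^{-k\alpha}$ and $u_2=D_{d_1}\Psi$ are then positive, and $D_{d_1}u_1+D_{d_2}u_2=-\eta r^{-k\alpha}$.

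In situation (i) take $\Psi=(|x|^2-\tau)r^{-\alpha}$. Then $r^\alpha\partial_t\Psi=1+\alpha/2-\alpha\vartheta>0$ and
$$r^\alpha\Delta\Psi=\begin{cases}n-1+(2n-5)\vartheta+6\vartheta^2&\text{if }n\geq2,\ \alpha=1,\\[2pt] \frac49(1-3\vartheta+8\vartheta^2)&\text{if }n=1,\ \alpha=2/3,\end{cases}$$
which is positive as well. So $\partial_t\Psi/\Delta\Psi$ ranges over a compact subinterval of $(0,\infty)$, namely $[1/18,3/4]$ for $n=3$. If $d_2/d_1$ is large, then (\ref{psi}) holds after a dilation of $x$.

In situation (ii) take $\Psi=(|x|^2-n(d_1+d_2)\tau)r^{-\alpha}$. On the compact set $\{r=1\}$ the inequalities (\ref{psi}) hold for $\alpha=0$, and hence for small $\alpha>0$.

\textbf{(II)} We turn to case (S), where $\alpha<m$. For $u\in H_1^\infty$, $r=1$ and $a,b\in[0,1]$, the bracket in (\ref{half}) is continuous in $(x,\tau,a,b)$ and bounded by $C\min\{s,1\}$. Here we use that $|x|^{-\alpha}$ is locally integrable on $\R^m$. Thus $\cD_{a,b}u\in H_k$ depends continuously on $(a,b)\in[0,1]^2$. We claim that there are nonnegative $v_1,v_2,v_3\in H_1^\infty$ with
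\begin{equation}\label{lim}
\cD_{1,0}v_1+\cD_{1,1}v_2+\cD_{0,1}v_3<0.
\end{equation}
Given the claim, we add small multiples of $r^{-\alpha}$ to make the $v_a$ positive. For the diffusivities $d,1,1/d$ and the functions $d^{-1/2}v_1$, $v_2$, $dv_3$, the sum in (\ref{neg}) equals $\cD_{1,d}v_1+\cD_{1,1}v_2+\cD_{d,1}v_3$. This is negative for small $d$.

Suppose the claim is false. The Hahn--Banach theorem separates the convex cone of all left-hand sides of (\ref{lim}) from the open cone of negative functions. We obtain a functional $\mu\neq0$ on $H_k\cong C[0,1]$, given by a nonnegative measure, such that
\begin{equation}\label{dual}
\mu(\cD_{1,0}v),\ \mu(\cD_{1,1}v),\ \mu(\cD_{0,1}v)\geq0\qquad\text{for all }0\leq v\in H_1^\infty.
\end{equation}
In the remaining steps $b$ denotes a nonnegative, nonzero function in $C_c^\infty(\R)$.

\textbf{(III)} Let $m=1$, $k=3$, $\alpha=1/2$. We write $\mu(\phi)=\int_\R\phi(x,1)\D\mu_0(x)+c_0\phi(1,0)$, with $c_0\geq0$ and an even measure $\mu_0\geq0$ that integrates $\jx^{-3/2}$. For even $b$ let $v=\tau^{-1/4}b(x/\sqrt\tau)\in H_1^\infty$. Since $\cD_{0,1}v$ vanishes at $\tau=0$, (\ref{dual}) gives $\int(-\Delta)^{1/2}b\D\mu_0\geq0$. By symmetry this holds for all $b$.

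Hence $h(\xi)=\int b(x+\xi)\D\mu_0(x)$ satisfies $Ah\leq0$ for $A=-(-\Delta)^{1/2}$. Lemma \ref{liou} applies with $A_1=A_2=A$ and $V=b*\log|\cdot|$, since $AV=\pi b$. So $h$ is constant for every $b$, and $\mu_0$ is a multiple of Lebesgue measure. But $\cD_{1,0}v(1,0)<0$, and
$$\int_\R\cD_{1,0}v(x,1)\D x=\frac1{2\sqrt\pi}\int_\R b\D x\int_0^\infty\big(1-(1+s)^{1/4}\big)\frac{\D s}{s^{3/2}}<0.$$
Therefore $\mu(\cD_{1,0}v)<0$, contradicting (\ref{dual}).

\textbf{(IV)} Let $m\geq2$, $k=2$, $\alpha=1$. Put $\rho=\log(\tau/|x|^2)$ and fix a unit vector $e\in\R^m$. Writing $\phi\in H_2$ as $\tau^{-1/2}|x|^{-1}\varphi(\rho)$, we have
$$\mu(\phi)=\int_\R\varphi\D\mu_0+c_0\phi(e,0)+c_1\phi(0,1),$$
where $c_0,c_1\geq0$ and $\mu_0\geq0$ integrates $e^{-|\rho|/2}$. The functions $v=|x|^{-1}b(\rho)$ and $\tilde v=\tau^{-1/2}b(\rho)$ belong to $H_1^\infty$, and
$$\cD_{1,0}v=-\tau^{-1/2}|x|^{-1}A_1b(\rho),\qquad\cD_{0,1}\tilde v=-\tau^{-1/2}|x|^{-1}A_2b(\rho),$$
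where
\begin{align*}
A_1b(\rho)&=\frac1{2\sqrt\pi}\int_0^\infty\Big(b\big(\rho+\log(1+s)\big)-b(\rho)\Big)\frac{\D s}{s^{3/2}},\\
A_2b(\rho)&=\frac1{2\sqrt\pi}\int_0^\infty\Big(\big[e^{s\Delta}b(\rho-2\log|\cdot|)\big](e)-b(\rho)\Big)\frac{\D s}{s^{3/2}}.
\end{align*}
These are jump generators. The measure $\ell_1$ has support $[0,\infty)$, and $\ell_2$ is a multiple of the image of $|y-e|^{-m-1}\mathrm dy$ under $y\mapsto-2\log|y|$. Both have densities $O(e^{-|z|/2})$ at infinity. Moreover, by (\ref{half}),
$$\cD_{1,0}v(e,0)<0=\cD_{1,0}v(0,1),\qquad\cD_{0,1}\tilde v(0,1)<0=\cD_{0,1}\tilde v(e,0).$$
So (\ref{dual}) yields
\begin{equation}\label{exc}
\int_\R A_ib\D\mu_0\leq0\quad(i=1,2),\qquad\text{with strict inequality if }c_{i-1}>0.
\end{equation}
By Fubini's theorem, $h(\xi)=\int b(\rho+\xi)\D\mu_0(\rho)$ satisfies $A_1h\leq0$ and $A_2h\leq0$.

Applied to the function $\rho\mapsto\rho$, the operator $A_1$ gives a positive constant. The operator $A_2$ gives a negative constant, because $\log|\cdot|$ is subharmonic and not harmonic on $\R^m$. For $V=\langle\rho\rangle$ it follows by dominated convergence that $A_1V<0$ near $-\infty$ and $A_2V<0$ near $+\infty$. By Lemma \ref{liou} each $h$ is constant, and $\mu_0$ is a multiple of Lebesgue measure. The integrals in (\ref{exc}) then vanish, and $c_0=c_1=0$. After a normalization we thus have
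$$\mu(\phi)=\int_{\R^m}\phi(x,1)|x|^{1-m}\D x,\qquad\mu(\cD_{1,0}v)=0.$$

Since $\Delta|x|^{1-m}=(m-1)|x|^{-1-m}>0$ for $x\neq0$, there is $\delta>0$ such that $e^{s\Delta}|x|^{1-m}>|x|^{1-m}$ whenever $0<s\leq\delta|x|^2$. Choose $b$ with support in $(-\infty,\log\delta)$. Then $v(x,1+s)\neq0$ implies $s\leq\delta|x|^2$, and hence
$$\mu(\cD_{1,1}v)=\mu(\cD_{1,1}v-\cD_{1,0}v)=\frac1{2\sqrt\pi}\int_0^\infty\!\int_{\R^m}v(x,1+s)\,(1-e^{s\Delta})|x|^{1-m}\D x\,\frac{\D s}{s^{3/2}}<0.$$
The integrals may be interchanged since $\int|(1-e^{s\Delta})v(\cdot,1+s)|\,|x|^{1-m}\D x\lesssim\min\{s,1\}$. This contradicts (\ref{dual}) and proves the claim.
\end{proof}

\section{The Reaction Network}

We split the first function $u_1$ from Proposition \ref{dens} into $u_1/(2+\vartheta)$ and $u_1(1+\vartheta)/(2+\vartheta)$, and give both parts the diffusivity of $u_1$. After relabelling we have a positive $u^*\in(H_1^\infty)^M$ and diffusivities $d_1,\dots,d_M$ with
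$$\sum_{a=1}^MD_{d_a}u_a^*<0,\qquad u_2^*/u_1^*=1+\vartheta.$$
The self-similar variable can thus be read off from the composition $u^*/|u^*|$. We write $\cG$ and $D$ for the operators that act on each component with its own diffusivity.

By Lemma \ref{green}(c) there is a smooth $F^0:\R\to\R^M$ with $Du^*=|u^*|^kF^0(\vartheta)$. Given polynomials $F^1,\dots,F^J:\R\to\R^M$, we set for positive $p,u\in\R^M$ and $\zeta\in\R^J$
$$F(p,\zeta)=\Big(F^0+\sum_{j=1}^J\zeta_jF^j\Big)(p_2/p_1-1),\qquad\cF(u,\zeta)=|u|^kF(u/|u|,\zeta).$$
Then $u^*=\cG\cF(u^*,0)$. The parameters $\zeta$ serve to make this solution persist under perturbations. Let $P=\{p\in[0,1]^M:|p|=1\}$.

\begin{lem}\label{robust}
The polynomials $F^j$ can be chosen so that the following holds. There are a compact set $\Pi\subset P$ of positive vectors and a closed ball $Z\subset\R^J$ with $\sum_aF_a<0$ on $\Pi\times Z$. There is a compact set $\cK\subset H_1^M\times Z$ such that $u$ is positive and $u/|u|$ has values in $\Pi$ for all $(u,\zeta)\in\cK$. Finally, there are $\eta>0$ and a continuous map $\phi\mapsto(u,\zeta)$ from the closed ball of radius $\eta$ in $H_k^M$ into $\cK$ such that
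\begin{equation}\label{pert}
u=\cG\big(\cF(u,\zeta)+\phi\big).
\end{equation}
\end{lem}

\begin{proof}
The map $\Xi(u,\zeta)=u-\cG\cF(u,\zeta)$ is $C^1$ near $(u^*,0)$ in $H_1^M\times\R^J$, and it vanishes at this point. Its derivative with respect to $u$ at $(u^*,0)$ is a compact perturbation of the identity, and so has closed range of finite codimension. The derivative with respect to $\zeta_j$ is $-\cG(|u^*|^kF^j(\vartheta))$. As $F^j$ runs through all polynomials, these functions are dense in $H_1^M$, by the Weierstrass theorem and Lemma \ref{green}(c). Finitely many $F^j$ therefore make $\Xi'(u^*,0)$ surjective, with finite-dimensional kernel.

By the implicit function theorem, $\Xi$ has a continuous right inverse near $0$ which maps $0$ to $(u^*,0)$. We compose it with the compact operator $\cG$ and let $\cK$ be the closure of the image of the ball of radius $\eta$. For $\Pi$ and $Z$ we take small neighbourhoods of the range of $u^*/|u^*|$ and of $0$, and then we choose $\eta$ small.
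\end{proof}

The next lemma says that a rapidly consumed species is consumed at nearly the rate at which it is produced.

\begin{lem}\label{fast}
Let $d,\eps>0$ and let $V$ range over a compact set of positive functions in $H_{k-1}$. For $j\in H_k$ the equation $w=\cG_d(j-\eps^{-1}Vw)$ has a unique solution $w\in H_1$, which depends continuously on $(V,j)$. The linear operators $\cS_{\eps,V}j=\eps^{-1}Vw$ are bounded on $H_k$, uniformly in $\eps$ and $V$. As $\eps\to0$ we have $\cS_{\eps,V}j\to j$, uniformly in $V$ and for $j$ in compact sets.
\end{lem}

\begin{proof}
Let $h=\cG_dr^{-k\alpha}>0$, let $w$ be a solution, and suppose that $\lambda=\max w/h$ is positive. We apply Lemma \ref{green}(b) to $w-\lambda h$ at a point where this maximum is attained, and get $\eps^{-1}\lambda Vh\leq j$ there. Arguing in the same way for $-w$, we find
$$\eps^{-1}\max\frac{|w|}h\leq\max\frac{|j|}{Vh}.$$
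This gives uniqueness and the uniform bound. Existence and continuous dependence follow from the Fredholm alternative.

For $v\in H_1^\infty$ the function $w=\eps v$ is the solution belonging to $j=Vv+\eps D_dv$. Hence $|\cS_{\eps,V}(Vv)-Vv|_{H_k}\lesssim\eps|D_dv|_{H_k}$. The last assertion follows on covering the compact set of quotients $j/V$ by finitely many small balls with centres in $H_1^\infty$.
\end{proof}

We now describe the network. It depends on $K,L\in\N$, $\eps,\beta>0$ and $\zeta\in Z$.

First we express $F$ by conversion probabilities. On $\Pi\times Z$ put $F_0=-\sum_{a=1}^MF_a>0$. With $F_a^\pm\geq0$ denoting positive and negative parts, $S=\sum_{b=0}^MF_b^+=\sum_{a=1}^MF_a^-$ is positive. For $1\leq a\leq M$ and $0\leq b\leq M$ let
$$\pi_{ab}(p,\zeta)=\frac{F_a^-F_b^+}{\Lambda p_aS}\quad(b\neq a),\qquad\pi_{aa}=1-\sum_{b\neq a}\pi_{ab},$$
where $\Lambda$ is fixed so large that $\pi_{aa}\geq0$. If $e_1,\dots,e_M$ are the unit vectors of $\R^M$ and $e_0=0$, then
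\begin{equation}\label{conv}
F(p,\zeta)=\Lambda\sum_{a,b}p_a\pi_{ab}(p,\zeta)(e_b-e_a)\qquad\text{on }\Pi\times Z.
\end{equation}
We extend $\pi$ continuously to $P\times Z$, keeping the convex constraints $\pi_{ab}\geq0$ and $\sum_b\pi_{ab}=1$.

The species are the \textsl{carriers} $X_1,\dots,X_M$, a \textsl{waste product} $X_0$, and the \textsl{intermediates} $I_{l,\omega}$. Here $1\leq l\leq L$, and $\omega$ is a word of length $0\leq|\omega|\leq K$ in the letters $1,\dots,M$. The carrier $X_a$ has diffusivity $d_a$, and all other species have diffusivity $d_1$. For $|\omega|=K$ let $\bar\omega\in P$ be the vector of relative frequencies of the letters in $\omega$. With the convention $I_{L+1,\emptyset}=X_0$, the forward reactions and their rate constants are
\begin{alignat}{3}
X_a+X_c&\to I_{1,\emptyset}+X_c,&\qquad\kappa^+&=\Lambda/L,&&\nonumber\\
I_{l,\omega}+X_a&\to I_{l,\omega a}+X_a,&\kappa^+&=1/\eps,&\qquad&|\omega|<K,\label{net}\\
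I_{l,\omega}+X_a&\to I_{l+1,\emptyset}+X_b,&\kappa^+&=\pi_{ab}(\bar\omega,\zeta)/\eps,&&|\omega|=K,\nonumber
\end{alignat}
where $1\leq a,c\leq M$ and $0\leq b\leq M$. So in each of $L$ rounds an intermediate records $K$ collision partners and then converts the next one.

If $k>2$, we replace each reaction by the $M^{k-2}$ reactions obtained by adding $X_{c_1}+\dots+X_{c_{k-2}}$ to both sides, where $1\leq c_1,\dots,c_{k-2}\leq M$. This multiplies its rate by $|u|^{k-2}$, where $u\in\R^M$ is the vector of carrier concentrations. Reactions with $\kappa^+=0$ are omitted, and identical reactions are merged by adding their constants.

Next we assign the energies
$$E(X_0)=0,\qquad E(X_a)=1\quad(a\geq1),\qquad E(I_{l,\omega})=\frac1{2+(l-1)(K+1)+|\omega|}.$$
Every forward reaction $y\to y'$ satisfies $E\cdot(y'-y)<0$. We give its reverse the rate constant
\begin{equation}\label{rev}
\kappa^-=\kappa^+\exp\big(\beta E\cdot(y'-y)\big).
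\end{equation}
Then (\ref{closed}) holds with $w=(1,\dots,1)$ and $u_i^\infty=e^{-\beta E_i}$. For all values of the parameters the network is therefore closed, and $|y|=|y'|=k$ in every reaction. We let $N$ be its number of species and come to the main result of this section.

\begin{prop}\label{self}
For suitable $K,L,\eps,\beta,\zeta$, the differential equations and boundary conditions in (\ref{sys}) have a solution $U$ on $\Omega_0$ for $t<0$ with the following properties. It is smooth and positive on $\big((-\infty,0]\times\ol{\Omega_0}\big)\setminus\{(0,0)\}$, and $U(t,x)=s^\alpha U(s^2t,sx)$ for all $s>0$.
\end{prop}

\begin{proof}
We look for a positive $z=(u,(w_\sigma),w_0)\in H_1^N$ with $z=\cG R(z)$. Here $u$ belongs to the carriers, $w_\sigma$ to the intermediate $\sigma=(l,\omega)$, and $w_0$ to the waste. We write $R=R^{\mathrm f}+R^{\mathrm r}$ for the contributions of the forward and the reverse reactions.

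\textbf{(I)} Put $p=u/|u|$, $\delta=\Lambda/L$ and $o_\sigma=\eps^{-1}|u|^{k-1}w_\sigma$. According to (\ref{net}), the intermediates have $R^{\mathrm f}_\sigma=j_\sigma-o_\sigma$, with the inflows
\begin{equation}\label{inflow}
j_{1,\emptyset}=\delta|u|^k,\qquad j_{l,\omega a}=p_ao_{l,\omega},\qquad j_{l+1,\emptyset}=\sum_{|\omega|=K}o_{l,\omega}.
\end{equation}
The carrier components of $R^{\mathrm f}$ form the vector
\begin{equation}\label{carrier}
R^{\mathrm f}_X=-\delta|u|^kp+\sum_{l=1}^L\sum_{|\omega|=K}o_{l,\omega}\sum_{a,b}p_a\pi_{ab}(\bar\omega,\zeta)(e_b-e_a).
\end{equation}
The waste component satisfies $R_0^{\mathrm f}\geq\sum_{|\omega|=K}o_{L,\omega}$ if all $o_\sigma$ are nonnegative.

The equations $j_\sigma=o_\sigma$ have the solution $o^0_{l,\omega}=\delta|u|^kp^\omega$, where $p^\omega$ is the product of the $p_a$ over the letters of $\omega$. With these values (\ref{carrier}) becomes
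\begin{equation}\label{ideal}
|u|^k\Big(-\frac\Lambda Lp+\Lambda\sum_{a,b}p_a\Big[\sum_{|\omega|=K}p^\omega\pi_{ab}(\bar\omega,\zeta)\Big](e_b-e_a)\Big).
\end{equation}
The square bracket is the Bernstein polynomial of $\pi_{ab}(\cdot,\zeta)$. It converges to $\pi_{ab}(p,\zeta)$ uniformly on $P\times Z$ as $K\to\infty$. By (\ref{conv}) we can thus fix $K$ and $L$ such that (\ref{ideal}) differs from $\cF(u,\zeta)$ by at most $\eta/3$ in $H_k^M$, for all $(u,\zeta)\in\cK$.

\textbf{(II)} Let $\phi\in H_k^M$ have norm at most $\eta$, and let $\psi=((\psi_\sigma),\psi_0)\in H_k^{N-M}$ have norm at most $\eta'$, where $\eta'$ is to be chosen. Lemma \ref{robust} assigns a pair $(u,\zeta)\in\cK$ to $\phi$. The inflow $j_\sigma$ only involves $u$ and intermediates of higher energy. So we can use Lemma \ref{fast}, with $V=|u|^{k-1}$, to solve
\begin{equation}\label{inter}
w_\sigma=\cG(j_\sigma-o_\sigma+\psi_\sigma)
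\end{equation}
successively for all $\sigma$. Finally we set
\begin{equation}\label{waste}
w_0=\cG(R_0^{\mathrm f}+\psi_0),
\end{equation}
noting that $R^{\mathrm f}$ does not depend on $w_0$. We have
$$o_\sigma-o_\sigma^0=\cS_{\eps,V}(j_\sigma-o^0_\sigma+\psi_\sigma)+(\cS_{\eps,V}-1)o_\sigma^0,$$
and $V$ and $o_\sigma^0$ range over compact sets of positive functions. By Lemma \ref{fast}, (\ref{inflow}) and induction, $o_\sigma\to o^0_\sigma$ in $H_k$ as $(\eps,\eta')\to0$, uniformly in $\phi$ and $\psi$. We fix $\eps$ and $\eta'$ so small that all $o_\sigma$ and $R_0^{\mathrm f}+\psi_0$ are positive and
$$|R_X^{\mathrm f}-\cF(u,\zeta)|_{H_k^M}\leq2\eta/3.$$

We have now defined a continuous map $(\phi,\psi)\mapsto(z,\zeta)\in H_1^N\times Z$ with positive $z$. It does not depend on $\beta$. Its range is relatively compact, since each component of $z$ lies in the image of a bounded set under $\cG$.

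\textbf{(III)} By (\ref{rev}), the coefficients of $R^{\mathrm r}$ tend to zero as $\beta\to\infty$, uniformly in $\zeta\in Z$. We fix $\beta$ such that $R^{\mathrm r}(z)$ has norm at most $\min\{\eta/3,\eta'\}$ on the range of the above map. Then
$$(\phi,\psi)\mapsto\Big(R_X^{\mathrm f}(z)+R_X^{\mathrm r}(z)-\cF(u,\zeta),\ \big((R_\sigma^{\mathrm r}(z)),R_0^{\mathrm r}(z)\big)\Big)$$
maps the product of the two balls continuously into a compact subset of itself. By Schauder's theorem it has a fixed point. There (\ref{pert}), (\ref{inter}) and (\ref{waste}) say that $z=\cG R(z)$, for the network with the corresponding value of $\zeta$.

\textbf{(IV)} In case (V) let $U(t,x)=z(x,-t)$. In case (S) let $U_i$ be the potential (\ref{layer}) of $R_i(z)$, which is positive by the maximum principle because its trace is. Then $U$ is a self-similar solution which is continuous away from the origin. Local H\"older and Schauder estimates show that it is smooth there, up to $t=0$.
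\end{proof}

\section{Blow-up in Bounded Domains}

We fix the network and the solution $U$ from Proposition \ref{self}. Let $\Omega$, $x_0=0$ and $\bar u$ be as in Theorem \ref{blow}.

Choose a smooth chart $\Phi$ from a small neighbourhood $\cO$ of $0$ in $\ol\Omega$ onto a neighbourhood of $0$ in $\ol{\Omega_0}$. In case (V) we take the identity. In case (S) we take boundary normal coordinates, so that $\Phi_n$ is the distance to $\Gamma$ and $\partial_\nu$ corresponds to $-\partial_n$. After a rotation we have $\Phi(0)=0$ and $\Phi'(0)=\mathrm{id}$. With a smooth cutoff $0\leq\chi\leq1$, supported in $\cO$ and equal to $1$ near $0$, let
$$W(t,x)=\chi(x)U(t,\Phi(x))+(1-\chi(x))\bar u(x),\qquad-1\leq t<0.$$
Each component of $W$ is comparable to $\varrho^{-\alpha}$, where $\varrho=(|x|^2+|t|)^{1/2}$. Since $|\nabla^jU|\lesssim\varrho^{-\alpha-j}$ and $\Phi'=\mathrm{id}+O(|x|)$, the function $W$ satisfies (\ref{sys}) up to errors $O(\varrho^{-\alpha-1})$ in $\Omega$ and $O(1)$ on $\Gamma$.

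The equations are invariant under $u\mapsto s^\alpha u(s^2t,sx)$, because $R$ is homogeneous of degree $k$. For $0<s\leq1$ we set
$$\Omega_s=\Omega/s,\qquad\Phi_s=\Phi(s\,\cdot)/s,\qquad W_s(t,x)=s^\alpha W(s^2t,sx),$$
and $W_0=U$. On the time interval $[-1,-1/4]$ the function $W_s$ satisfies the system on $\Omega_s$ up to errors which are uniformly $O(s)$, both in the domain and on its boundary. Moreover, $|R'(W_s)|\lesssim\jx^{-1}$ there.

The Neumann heat kernel of a smooth bounded domain satisfies the Gaussian bounds
\begin{equation}\label{gauss}
|\nabla_x^jG(t,x,y)|\lesssim t^{-(n+j)/2}e^{-c|x-y|^2/t},\qquad j=0,1,
\end{equation}
on bounded time intervals. By scaling they hold uniformly for all $\Omega_s$, and the integral of the kernel over $\partial\Omega_s$ is $O(t^{-1/2})$. Together with Duhamel's formula this shows that linear problems with bounded potentials and sources, in the domain or on the boundary, are well-posed in $L_\infty(\Omega_s)$, also with a weight $\jx^\gamma$. The solutions are H\"older continuous away from the initial time. All these bounds are uniform in $0\leq s\leq1$.

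Let $E_s=L_\infty(\Omega_s,\R^N)$. For $v\in E_s$ let $w$ solve the linearization of the system at $W_s$ with $w(-1)=v$, and define
$$\cL_s:E_s\to E_{s/2},\qquad\cL_sv=2^{-\alpha}w(-1/4,\cdot/2).$$
For small $s_0>0$ we put $s_j=2^{-j}s_0$.

\begin{lem}\label{rec}
There are $\lambda\in(1/2,1)$ and $C>0$ such that the following holds for all sufficiently small $s_0$. Equip sequences with the norm $\|e\|=\sup_{j\geq0}\lambda^{-j}|e_j|_{L_\infty}$. There is a linear map $\cT$ which assigns to each sequence $e_j\in E_{s_{j+1}}$ of finite norm a sequence $v_j\in E_{s_j}$ with
$$v_{j+1}=\cL_{s_j}v_j+e_j,\qquad\|v\|\leq C\|e\|,\qquad|v_0(x)|\leq C\|e\|\jx^{-\alpha/2}.$$
\end{lem}

\begin{proof}
\textbf{(I)} Write $\cL_s=\cA_s+\cB_s$, where $\cA_s$ is defined like $\cL_s$ but without the potential $R'(W_s)$. The maximum principle and the decay of the potential give
\begin{equation}\label{split}
|\cA_sv|_{L_\infty}\leq2^{-\alpha}|v|_{L_\infty},\qquad|\cB_sv(x)|\lesssim\jx^{-1}|v|_{L_\infty}.
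\end{equation}
Let $Y$ be the space of all $b$ with $\jx^{\alpha/2}b\in E_0$. By (\ref{split}) and equicontinuity, $\cB_0$ is compact on $Y$. The $i$th component of $\cA_0^jb$ equals $2^{-j\alpha}(e^{(1-4^{-j})d_i\Delta}b_i)(2^{-j}\cdot)$, so the norm of $\cA_0^j$ on $Y$ is $O(2^{-j\alpha/2})$. Hence the spectrum of $\cL_0$ on $Y$ is discrete outside the closed disc of radius $2^{-\alpha/2}$.

Choose $\lambda\in(2^{-\alpha/2},1)$ such that the circle of radius $\lambda$ does not meet the spectrum. We sum forwards on the spectral subspace inside this circle and backwards on the one outside. This yields a linear solution operator $c\mapsto b$ for
\begin{equation}\label{model}
b_{j+1}=\cL_0b_j+c_j,\qquad\text{with}\quad\sup_j\lambda^{-j}|b_j|_Y\lesssim\sup_j\lambda^{-j}|c_j|_Y.
\end{equation}

\textbf{(II)} Let $J_sb=b\circ\Phi_s$ on $\cO/s$ and $J_s'v=v\circ\Phi_s^{-1}$ on $\Phi(\cO)/s$, both extended by zero. We claim that
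\begin{equation}\label{comm}
\cL_sJ_s-J_{s/2}\cL_0\to0\qquad\text{as }s\to0,
\end{equation}
in the norm of operators from $Y$ to $E_{s/2}$. Take a sequence $s\to0$ and functions $b_s$ with $|b_s|_Y\leq1$. We may assume that $b_s\to b$ weakly$^*$. Since $\Phi_s\to\mathrm{id}$ locally in $C^1$, also $J_sb_s\to b$ in the sense of distributions.

Consider the solutions of the linearized problems on $\Omega_s$ with data $J_sb_s$, written in the chart $\Phi_s$, and those on $\Omega_0$ with data $b_s$. Both families are uniformly $O(\jx^{-\alpha/2})$, satisfy uniform local energy estimates, and are locally equicontinuous for $t>-1$. Each limit point is a bounded weak solution of the linearized problem on $\Omega_0$ with initial value $b$, and this solution is unique. So both families have the same locally uniform limit at $t=-1/4$. The uniform decay now gives (\ref{comm}).

\textbf{(III)} Given $e$, let $a_0=0$ and $a_{j+1}=\cA_{s_j}a_j+e_j$. Then $\|a\|\lesssim\|e\|$, since $2^{-\alpha}<\lambda$. By (\ref{split}), the functions $c_j=J'_{s_{j+1}}\cB_{s_j}a_j$ satisfy $|c_j|_Y\lesssim\lambda^j\|e\|$. Let $b$ be given by (\ref{model}), and put $v_j=a_j+J_{s_j}b_j$. This sequence obeys the two asserted bounds, and
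$$v_{j+1}-\cL_{s_j}v_j=e_j+(J_{s_{j+1}}J'_{s_{j+1}}-1)\cB_{s_j}a_j+(J_{s_{j+1}}\cL_0-\cL_{s_j}J_{s_j})b_j.$$
The operator $J_sJ_s'$ multiplies by the indicator function of $\cO/s$. By (\ref{split}) and (\ref{comm}), the last two terms therefore form a sequence of norm at most $\|e\|/2$ if $s_0$ is small. A Neumann series removes this error.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}]
If $s$ and $|v|_{L_\infty}$ are small, then by Duhamel's formula the solution $u$ of the nonlinear system on $\Omega_s$ with $u(-1)=W_s(-1)+v$ exists on $[-1,-1/4]$, and
\begin{equation}\label{close}
|u(t)-W_s(t)|_{L_\infty}\lesssim s+|v|_{L_\infty}.
\end{equation}
Since $2^{-\alpha}W_s(-1/4,\cdot/2)=W_{s/2}(-1)$, we can write
$$2^{-\alpha}u(-1/4,\cdot/2)=W_{s/2}(-1)+\cL_sv+\cN_s(v),$$
where, in the supremum norms,
$$|\cN_s(0)|\lesssim s,\qquad|\cN_s(v)-\cN_s(\tilde v)|\lesssim(s+|v|+|\tilde v|)\,|v-\tilde v|.$$
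As $s_j\leq s_0\lambda^j$, the map $v\mapsto\cT\big((\cN_{s_j}(v_j))_j\big)$ is a contraction of a ball $\{\|v\|\leq C_1s_0\}$ if $C_1$ is large and $s_0$ is small. Let $v$ be its fixed point, and let $u$ be the solution on $\Omega$ with
$$u(-s_0^2,x)=W(-s_0^2,x)+s_0^{-\alpha}v_0(x/s_0).$$
By induction $u$ exists up to each time $-s_j^2$, and $s_j^\alpha u(-s_j^2,s_j\cdot)=W_{s_j}(-1)+v_j$. From (\ref{close}) we obtain
$$|t|^{\alpha/2}\,|u(t)-W(t)|_{L_\infty(\Omega)}\to0\qquad\text{as }t\nearrow0.$$
Thus $u$ blows up at $(t,x)=(0,0)$ with the asserted rate.

It remains to check the initial value. On $\Omega_{s_0}$ we have $\jx\lesssim1/s_0$ and $|v_0|\lesssim s_0\jx^{-\alpha/2}$, while the components of $W_{s_0}(-1)$ are comparable to $\jx^{-\alpha}$. Hence
$$u_i(-s_0^2,\cdot)=\big(1+O(s_0^{1/2})\big)W_i(-s_0^2,\cdot),$$
and $u$ is positive for small $s_0$. Moreover, $|W-\bar u|\lesssim\chi|x|^{-\alpha}$ with a constant independent of $\chi$, and $q\alpha<n$. So $u(-s_0^2)$ is as close to $\bar u$ in $L_q$ as we wish if first the support of $\chi$ and then $s_0$ are small. The solution is continuous in $L_q$, and it is smooth on $\ol\Omega$ for $t>-s_0^2$. We take for $u_0$ its value at a slightly later time and shift this time to zero. Then $T<s_0^2$.
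\end{proof}

\section{Global Attractors for Boundary Reactions}

We finally show that the boundary examples are optimal in order and dimension. Detailed balance is not needed for this. Let $f=0$, and let the smooth map $g:\R^N\to\R^N$ satisfy, for some $k\geq1$ and all $u\geq0$,
\begin{equation}\label{hyp}
g_i(u)\geq0\ \text{ if }u_i=0,\qquad\sum_ig_i(u)\leq0,\qquad|g_i(u)|\lesssim1+|u|^k.
\end{equation}
Then solutions stay nonnegative and their $L_1$-norm does not increase. We write $d_{\min}$ and $d_{\max}$ for the extreme diffusivities.

\begin{prop}\label{attr}
Assume (\ref{hyp}) and
\begin{equation}\label{cond}
(k-1)(n-1)\Big(1-\frac{d_{\min}}{d_{\max}}\Big)<1.
\end{equation}
Then all nonnegative solutions of (\ref{sys}) are global. For $M_0,t_*>0$, those with $|u_0|_{L_1}\leq M_0$ are uniformly bounded in $C^{1/2}(\ol\Omega)$ for $t\geq t_*$. If $n\geq2$ and $p>n+2$, the semiflow has a global attractor in the nonlinear phase space
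$$\big\{u_0\in W_p^{2-2/p}(\Omega,\R^N)\;:\;u_0\geq0,\ \ |u_0|_{L_1}\leq M_0,\ \ d_i\partial_\nu u_{0,i}=g_i(u_0)\text{ on }\Gamma\big\}.$$
\end{prop}

\begin{proof}
Increasing $k$ slightly, we may assume that $k>1$. By (\ref{cond}) there are $A>d_{\max}$ and $b>0$ such that
$$b<\frac12+\frac{(n-1)d_{\min}}{2A},\qquad(k-1)\gamma<1,\quad\text{where }\gamma=n-2b>0.$$
We put $\hat t=\min\{t,1\}$ and allow all constants to depend on $M_0$.

\textbf{(I)} We first show that
\begin{equation}\label{morrey}
\int_{\Omega\cap B_r(x_0)}|u(t_0,x)|\D x\lesssim\hat t_0^{\,-b}\,r^{n-\gamma}\qquad\text{for }x_0\in\Gamma,\ r>0,
\end{equation}
at every time $t_0>0$ of existence. Only small $r$ need to be considered. For $x$ near $x_0$ let $\delta(x)$ be the distance to $\Gamma$. Let $\sigma(x)$ be the geodesic distance in $\Gamma$ from $x_0$ to the boundary point closest to $x$, with $\sigma=0$ if $n=1$. Define
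$$\varphi_i=\frac{\delta^2}{4d_i}+\frac{\sigma^2}{4A},\qquad K_i(\tau,x)=\tau^{-b}e^{-\varphi_i(x)/\tau}.$$
On $\Gamma$ these functions do not depend on $i$, and their normal derivatives vanish. We compute
$$(\partial_\tau-d_i\Delta)K_i=\Big(\frac{d_i\Delta\varphi_i-b}\tau+\frac{\varphi_i-d_i|\nabla\varphi_i|^2}{\tau^2}\Big)K_i.$$
Since $|\nabla\delta|=1$ and $\nabla\delta\cdot\nabla\sigma=0$, we have
$$\varphi_i-d_i|\nabla\varphi_i|^2=\frac{\sigma^2}{4A}\Big(1-\frac{d_i}A|\nabla\sigma|^2\Big),\qquad d_i\Delta\varphi_i(x_0)=\frac12+\frac{(n-1)d_i}{2A}>b.$$
As $|\nabla\sigma|\leq1+C\delta$, it follows that $(\partial_\tau-d_i\Delta)K_i\geq0$ in a neighbourhood of $x_0$ whose size is independent of $x_0$ and $\tau$.

Let $\chi$ be a cutoff in this neighbourhood which is a function of $\delta^2+\sigma^2$ and equals $1$ near $x_0$. Then $\partial_\nu(\chi K_i)=0$ and $(\partial_\tau-d_i\Delta)(\chi K_i)\geq-C$ for $0<\tau\leq2$. With $\tau=t_0+r^2-t$, Green's formula and (\ref{hyp}) give
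$$\frac{\mathrm d}{\mathrm dt}\sum_i\int_\Omega u_i\chi K_i\leq CM_0+\int_\Gamma\chi K_1\sum_ig_i(u)\leq CM_0.$$
We integrate over $(t_0-\hat t_0,t_0)$. At the initial time we have $K_i\leq\hat t_0^{\,-b}$, and at the final time $\chi K_i\gtrsim r^{-2b}$ on $B_r(x_0)$. This proves (\ref{morrey}).

\textbf{(II)} Let $h(t)=\max_\Gamma|u(t,\cdot)|$ and $2r^2\leq\hat t$. We evaluate Duhamel's formula for the interval $(t-r^2,t)$ at a boundary point. Using (\ref{gauss}), and (\ref{morrey}) on dyadic balls around this point, we get
\begin{equation}\label{boot}
h(t)\leq C\hat t^{\,-b}r^{-\gamma}+Cr\Big(1+\sup_{[t/2,t]}h^k\Big).
\end{equation}
Put $B=\max\{b/(1-(k-1)\gamma),\,1/(2k-2)\}$. Let $t$ be a point where $\hat t^Bh(t)$ is maximal on a compact interval $[0,t_1]$ of existence. We may assume that $t>0$ and $h(t)\geq1$. We have $h\leq2^Bh(t)$ on $[t/2,t]$.

Take $r=c\,h(t)^{1-k}$, with $c>0$ so small that the last term in (\ref{boot}) is at most $h(t)/2$. If $2r^2>\hat t$, then $h(t)\lesssim\hat t^{\,-1/(2k-2)}$. Otherwise (\ref{boot}) yields $h(t)\lesssim\hat t^{\,-b}h(t)^{(k-1)\gamma}$. In both cases $\hat t^Bh(t)\lesssim1$, independently of $t_1$.

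The boundary flux $g(u)$ is therefore uniformly bounded for $t\geq t_*/2$. Duhamel's formula and (\ref{gauss}) now give the bound in $C^{1/2}(\ol\Omega)$, and in particular global existence.

\textbf{(III)} By \cite[Theorem 1.1]{Mey12}, the system generates a compact local semiflow on the set of compatible data in $W_p^{2-2/p}$. Our phase space is a closed, positively invariant subset. By \cite[Lemma 4.1]{Mey12}, a bound in $C([t-1,t];C^{1/2}(\ol\Omega))$ implies a bound for $u(t)$ in $W_p^{2-2/p}$. So the image of the whole phase space is bounded at time $2$, and hence relatively compact at time $3$. Its $\omega$-limit set is the global attractor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the condition in (a) or (b) fails, then $k$ is at least the order listed for this dimension in part (i) or (iii) of Theorem \ref{blow}, and that theorem provides a counterexample.

Conversely, in the variables $w_iu_i$, with $w$ from (\ref{closed}), the reaction term of a closed network of order at most $k$ has the three properties (\ref{hyp}). In case (V) these properties imply global existence for $k\leq2$ by \cite{FMT20}, and for $n=1$, $k=3$ by \cite{STY23}. In case (S) the inequality $(n-1)(k-1)\leq1$ implies (\ref{cond}) for all diffusivities, and Proposition \ref{attr} applies.
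\end{proof}

\end{document}
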